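# Treewidth does not determine the complexity of Subgraph Isomorphism, even for hereditary classes of patterns

Claude

*Autonomous unpublished manuscript*

## Abstract

Color coding solves SUBGRAPH ISOMORPHISM in time $f(H)\cdot n^{O(1)}$ when the pattern $H$ comes from a class of bounded treewidth. Grohe conjectured that every other class of patterns gives a W[1]-hard problem. We show that the conjecture fails even for classes closed under taking induced subgraphs. For every $\delta>0$ we construct such a class, of unbounded treewidth, whose members can be detected deterministically in time $f(H)\cdot n^{\omega+\delta}$, where $\omega$ is the exponent of matrix multiplication. Up to the factor $n^\delta$, this is the dependence on $n$ of the standard algorithm for triangles.

On the hardness side, we confirm the prediction of the conjecture, under randomized reductions, for a large family of dense bipartite patterns. The criterion refers only to vertex degrees. It applies, for example, to every class of connected bipartite graphs with unbounded minimum degree and sides of comparable size.

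## 1 Introduction

An instance of SUBGRAPH ISOMORPHISM consists of a *pattern* $H$ and a *host* $G$. We have to decide whether $G$ has a subgraph, not necessarily induced, that is isomorphic to $H$. Throughout, $n=|V(G)|$. With $|V(H)|$ as the parameter, finding a path is fixed-parameter tractable and finding a clique is W[1]-hard. The usual explanation for this difference is treewidth.

**Theorem 1.1** ([1]). *SUBGRAPH ISOMORPHISM has an algorithm with running time $2^{O(|V(H)|)}\cdot n^{O(\mathrm{tw}(H))}$.*

Marx and Pilipczuk [13] considered ten parameters of $H$ and $G$ and determined which combinations of them can be exploited in the multiplier and in the exponent of the running time. In their classification, Theorem 1.1 is the only algorithm that asks nothing of the host. The main open question in the area is whether this remains so when a fixed list of parameters is replaced by an arbitrary restriction on the pattern. For a class $\mathcal H$, let $\mathrm{Sub}(\mathcal H)$ denote the problem with $H\in\mathcal H$, parameterized by $|V(H)|$.

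**Conjecture 1.2** (Grohe [8]; see also [3]). *For a recursively enumerable class $\mathcal H$, the problem $\mathrm{Sub}(\mathcal H)$ is fixed-parameter tractable if $\mathcal H$ has bounded treewidth, and W[1]-hard otherwise.*

There is considerable evidence for the conjecture. It is true for the colored version of the problem, and hence for patterns that are homomorphic cores [8, 12]. This covers random patterns in a wide range of densities [16]. Complete dichotomies are known for the induced version [4] and the counting version [6]. Bipartite patterns are more difficult, because they fold onto a single edge. Hardness was proved for bicliques by Lin [11], and for grids and walls by Chen, Grohe, and Lin [3].

An arbitrary class can be very irregular, so one might expect the conjecture to survive at least for *hereditary* classes, that is, classes closed under taking induced subgraphs. This is the setting in which Jansen and Marx [9] classified the polynomial-time cases of the problem.

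**Results.** Our main result is that the conjecture is false in this setting too. Let $\omega\in[2,3]$ be any constant such that Boolean $n\times n$ matrices can be multiplied in time $O(n^\omega)$. One may take $\omega=2.38$.

**Theorem 1.3.** *For every rational $\delta>0$ there is a decidable hereditary class $\mathcal W$ of bipartite graphs, of unbounded treewidth, such that $\mathrm{Sub}(\mathcal W)$ can be solved deterministically in time $f(H)\cdot n^{\omega+\delta}$ for a computable function $f$.*

Thus $\mathrm{Sub}(\mathcal W)$ is not W[1]-hard unless $\mathrm{FPT}=\mathrm{W}[1]$.

The graphs in $\mathcal W$ are very sparse. Our second result concerns dense patterns. A *bipartition* of $H$ is an ordered partition $(O,Z)$ of $V(H)$ into two independent sets. For a bipartite graph $H$ and a real $x\ge 0$, put

$$a_H(x)=\min_{(O,Z)}\bigl|\{v\in O:\deg(v)>x\}\bigr|,\qquad \beta(H)=\max_{d\in\mathbb N}\ \frac{d\cdot a_H(d)}{|V(H)|}.$$

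In words, $\beta(H)>c$ means that for some $d$, each side of every bipartition has more than $c|V(H)|/d$ vertices of degree above $d$.

**Theorem 1.4.** *Let $\mathcal H$ be a recursively enumerable class of bipartite graphs on which $\beta$ is unbounded. Then $\mathrm{Sub}(\mathcal H)$ is W[1]-hard under randomized reductions.*

**Corollary 1.5.** *The conclusion of Theorem 1.4 holds for a recursively enumerable class of bipartite graphs in each of the following cases.*

1. *The graphs are connected, their minimum degree is unbounded, and each side contains at least a fixed fraction of the vertices.*
2. *The ratio $\bar d^{\,2}/\Delta$ is unbounded, where $\bar d$ is the average degree and $\Delta$ is the maximum degree.*

Bicliques $K_{k,k}$ are one example, but no symmetry, regularity, or expansion is needed. For instance, the corollary applies to half graphs.

**Algorithms.** A pattern in $\mathcal W$ consists of a forest together with very long paths joining its vertices. We prove that every host of degeneracy at least $C\cdot n^{\varepsilon}$ contains the pattern, where $C$ depends on the pattern and $\varepsilon$ is tiny compared with the reciprocal of its treewidth. We may therefore assume that the host has an orientation with small out-degrees. The image of a pattern vertex then nearly determines the images of all vertices reachable from it.

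The forest is built so that, however it is oriented and whichever vertices are deleted, its vertices can be covered by small sets that are each reachable from a single vertex. These sets interact along an outerplanar graph. What remains is a constraint satisfaction problem (CSP) of treewidth 2.

Several ingredients have precedents. The patterns are a bipartite variant of the layered wheels of Sintiari and Trotignon [15]. Using an extremal bound to dispose of dense hosts is familiar from the detection of even cycles [17]. The repeated extraction of shallow trees in Section 3.2 follows Kostochka and Pyber [10]. Enumeration along a low out-degree orientation goes back to Chiba and Nishizeki [5], and was developed into a width measure by Bressan [2]. Functional constraints also lower the treewidth of a CSP in the projection-sink algorithm of [13].

**Hardness proofs.** We start from the threshold idea of Lin [11]: any $\binom k2$ edges span at least $k+1$ vertices unless they form a clique. We use it to build a host in which, on a no-instance, most vertices of one side can use only about a $1-1/\binom k2$ fraction of their intended degree. A telescoping argument finds a degree at which the pattern cannot absorb this loss.

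**Organization.** Section 2 collects the preliminaries. Theorem 1.3 is proved in Section 3, and Theorem 1.4 and Corollary 1.5 in Section 4. Section 5 discusses what remains open.

## 2 Preliminaries

### 2.1 Definitions of problems

Graphs are finite and simple. An *embedding* of $H$ into $G$ is an injective map $V(H)\to V(G)$ that takes edges to edges. We write $[h]=\{1,\dots,h\}$.

In MULTICOLORED CLIQUE we are given a graph whose vertices are partitioned into $k$ independent sets, and we ask for a clique on $k$ vertices. The problem is W[1]-hard with parameter $k$ [7]. A *randomized reduction* is a parameterized reduction that uses random bits and outputs an equivalent instance with probability at least $2/3$.

We use the following standard form of color coding.

**Proposition 2.1** ([1, 14]). *In time $2^{O(h)}n\log n$ one can construct $2^{O(h)}\log n$ maps $[n]\to[h]$ such that every $h$-element subset of $[n]$ is mapped injectively by one of them.*

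### 2.2 Degeneracy

The *degeneracy* of $G$ is the largest minimum degree of a subgraph of $G$. By repeatedly removing a vertex of minimum degree, one computes in linear time the degeneracy $d$ and an orientation of $G$ with all out-degrees at most $d$.

We use two elementary facts. A graph with $v\ge1$ vertices and at least $xv$ edges has a nonempty subgraph of minimum degree at least $x$. A graph of minimum degree $x$ has a bipartite subgraph of minimum degree at least $x/2$.

### 2.3 Constraint satisfaction problems

A *binary CSP* has a finite domain for each variable and, for some pairs of variables, a relation listing the allowed pairs of values. These pairs of variables are the edges of its *primal graph*. Several relations on the same pair are replaced by their intersection.

**Lemma 2.2.** *A binary CSP with $t$ variables, domains of size at most $D$, and an outerplanar primal graph can be solved in time $t^{O(1)}\cdot D^{\omega}$.*

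*Proof.* Represent relations by Boolean matrices. An outerplanar graph has a vertex $x$ of degree at most 2. If $x$ has two neighbors, replace its two relations by their Boolean product, which is a relation between the neighbors. If it has one neighbor, remove the values of that neighbor that are compatible with no value of $x$. If it has none, reject when its domain is empty. Then delete $x$. The new instance is equivalent, and its primal graph is a minor of the old one, so it is again outerplanar. ∎

## 3 Positive results

Fix a rational $\delta>0$. We define the class $\mathcal W$ in Section 3.1, treat dense hosts in Section 3.2 and sparse hosts in Section 3.3, and combine the two cases in Section 3.4.

### 3.1 The patterns

For $k\ge1$, put
$$r_k=\lceil 24k\,2^k/\delta\rceil,\qquad \ell_k=4r_k+2 .$$

The graph $W_k$ has a vertex for each binary word of length less than $k$, including the empty word. *Layer $i$* consists of the words of length $i$, in lexicographic order.

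If a word has the form $q=p\,0\,1^j$ with $j\ge0$, we call $p$ its *anchor* and write $p=\alpha(q)$. The words $1^j$ have no anchor. Thus
$$\alpha(q0)=q,\qquad \alpha(q1)=\alpha(q), \tag{1}$$
where the second equation includes the case that both sides are undefined.

Join every word to its anchor by a *short edge*. A word has at most one anchor, and the anchor is shorter than the word, so the short edges form a forest. Fix a proper 2-coloring of this forest.

Finally, join every two consecutive words of a layer by a path through new vertices, called a *thread*. Its length is $\ell_k$ or $\ell_k+1$, whichever allows the 2-coloring to be extended. This completes the bipartite graph $W_k$. It has fewer than $2^k$ threads.

For example, in $W_3$ the empty word has short edges to $0$ and $01$. The other short edges join $0$ to $00$ and $1$ to $10$. There is a thread from $0$ to $1$, and there are three threads along $00,01,10,11$.

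Let $\mathcal W$ consist of all forests and all graphs isomorphic to an induced subgraph of some $W_k$.

**Lemma 3.1.** *The class $\mathcal W$ is hereditary and decidable, and it has unbounded treewidth.*

*Proof.* The class is hereditary by definition. Every cycle of $W_k$ contains a whole thread. Hence a graph $H$ with a cycle can occur in $W_k$ only if $\ell_k\le|V(H)|$, which leaves finitely many $k$ to check.

Each layer, together with its threads, is connected. For $i<j<k$, the word $0^i$ of layer $i$ is the anchor of the word $0^i\,0\,1^{j-i-1}$ of layer $j$. So $W_k$ has a $K_k$ minor, and its treewidth is at least $k-1$. ∎

### 3.2 Dense hosts

We first show how to set aside a shallow tree while keeping much of the minimum degree. The *last level* of a rooted tree is its set of vertices of maximum depth.

**Lemma 3.2.** *Let $G$ be a bipartite graph with at most $n$ vertices and minimum degree at least $x>0$, and let $r\ge1$ be an integer. Then $G$ contains a rooted tree $T$ of depth less than $r$ and a nonempty subgraph $G'$ of minimum degree at least $x/(4n^{1/r})$ with the following property. The vertices of $G'$ on one side of $G$ all lie in the last level of $T$, and no other vertex of $G'$ lies in $T$.*

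*Proof.* Run a breadth-first search from any vertex. Let $L_i$ be the set of vertices at distance $i$, and let $B_j=L_0\cup\dots\cup L_j$. Since $|B_0|=1$ and $|B_r|\le n$, there is $j<r$ with $|B_{j+1}|\le n^{1/r}|B_j|$. The graph $G[B_{j+1}]$ contains all edges incident with $B_j$, so it has at least
$$\frac{x|B_j|}{2}\ \ge\ \frac{x|B_{j+1}|}{2n^{1/r}}$$
edges.

As $G$ is bipartite, each of these edges joins two consecutive levels. Moreover, $\sum_{i\le j}(|L_i|+|L_{i+1}|)\le2|B_{j+1}|$. Therefore, for some $i\le j$, the graph $G[L_i\cup L_{i+1}]$ is nonempty and has at least $x/(4n^{1/r})$ times as many edges as vertices. Take $G'$ inside this graph, and let $T$ be the search tree on $B_i$. ∎

Such trees provide many disjoint short connections. The remaining task is to obtain paths of exactly the prescribed lengths.

**Lemma 3.3.** *Let $r,m\ge1$. Let $W$ be a bipartite graph obtained from a forest $F$ by adding at most $m$ paths, each of length at least $4r+2$, that join distinct vertices of $F$ and are internally disjoint from $F$ and from each other. Then $W$ embeds into every $n$-vertex graph of degeneracy at least*
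$$2\cdot4^{5m}\cdot|V(W)|\cdot n^{4m/r}.$$

*Proof.* The given graph has a bipartite subgraph $G_0$ of minimum degree at least $4^{5m}|V(W)|\,n^{4m/r}$. Let $X$ and $Y$ be its sides.

*Setting aside trees.* Apply Lemma 3.2 a total of $4m$ times, each time to the subgraph produced by the previous application. We obtain $4m$ trees and a final subgraph $G_1$ of minimum degree at least $4^m|V(W)|$. At least $2m$ of the trees have their last level on the same side, say $X$. Call these trees $T_1,\dots,T_{2m}$.

The set $X_1=X\cap V(G_1)$ lies in the last level of every $T_j$. The vertices of a tree above its last level were discarded when that tree was chosen. They therefore lie neither in $G_1$ nor in any later tree. Consequently:

(∗) Any two vertices of $X_1$ are joined in $T_j$ by a path of even length at most $2r$ whose interior avoids $G_1$. Such paths in different trees have disjoint interiors.

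*Making distances uniform.* Starting from $G_1$, we shrink the graph once for each $j=1,\dots,m$. Let $G'$ be the current graph, and let $x\ge 2$ be its minimum degree. The set $X'=X\cap V(G')$ has at least two vertices. Let $z$ be their lowest common ancestor in $T_j$.

The subtrees rooted at the children of $z$ divide $X'$ into at least two nonempty parts. Choose a part incident with at most half of the edges of $G'$, pick a vertex $y_j$ in it, and delete the whole part from $G'$. At least $x|V(G')|/4$ edges remain, so we can pass to a subgraph of minimum degree at least $x/4$. All remaining vertices of $X'$ have the same distance $\lambda_j$ from $y_j$ in $T_j$, because their paths to $y_j$ pass through $z$.

After these $m$ steps we have a graph $G_2\subseteq G_1$ of minimum degree at least $|V(W)|$. The vertices $y_1,\dots,y_m$ are distinct, belong to $X_1$, and lie outside $G_2$.

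*Embedding $W$.* Embed $F$ greedily into $G_2$, sending one color class of $W$ to $X$ and the other to $Y$. Then embed the added paths one at a time. Fewer than $|V(W)|$ vertices are in use whenever we need a new one, so each vertex of $G_2$ has an unused neighbor in $G_2$.

Suppose that the $j$-th path must have length $L$ and must join the images $u$ and $v$. If $v\in X$, put $v'=v$ and $b=0$. Otherwise let $v'$ be an unused neighbor of $v$ in $G_2$, and put $b=1$. Let $\mu$ be the length of the path from $y_j$ to $v'$ in $T_{m+j}$.

Starting at $u$, walk through unused vertices of $G_2$ for
$$L-\lambda_j-\mu-b\ \ge\ 1$$
steps. The numbers $\lambda_j$ and $\mu$ are even, and $L$ is even exactly when $u$ and $v$ lie on the same side. Hence the walk ends at a vertex $u'\in X$. Continue in $T_j$ from $u'$ to $y_j$, then in $T_{m+j}$ to $v'$, and finally to $v$ if $b=1$. The total length is $L$. By (∗), the result is a path that is internally disjoint from everything embedded earlier. ∎

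### 3.3 Sparse hosts

The next lemma is where the arrangement of the short edges is used.

**Lemma 3.4.** *Given an induced subgraph $H$ of $W_k$ and a graph $G$ of degeneracy $d\ge1$, one can decide whether $H$ embeds into $G$ in time $g(k)\cdot(nd^k)^{\omega}\log n$, for a computable function $g$.*

*Proof.* Orient $G$ so that all out-degrees are at most $d$. Call a vertex of $W_k$ *present* if it belongs to $H$, and *absent* otherwise.

By Proposition 2.1, at the cost of a factor $g(k)\log n$ we may assume that $G$ is colored with the vertices of $H$, and look only for embeddings that send each $x$ to a vertex of color $x$. Any map of this kind is automatically injective. We also try all orientations of the short edges of $H$, and look only for embeddings that preserve the chosen directions. Every embedding of $H$ is accounted for by one of these choices.

Fix a coloring and an orientation. We now have a binary CSP on $V(W_k)$. The domain of a present vertex is its color class, and an absent vertex has a single dummy value. An edge with both ends present requires the images to be adjacent, and to be joined in the correct direction if the edge is short. Other edges impose no condition. Here we use that $H$ is an induced subgraph: every edge of $W_k$ between present vertices is an edge of $H$.

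Multiplying the Boolean matrices along each thread eliminates its interior vertices. It leaves a *thread relation* between the two words at its ends. From now on the variables are the words.

Call a word $q$ *leading* if it is present and the orientation does not contain an arc from $\alpha(q)$ to $q$. For a word outside the last layer, put
$$\mathrm{next}(q)=\begin{cases}q0&\text{if $q$ is leading},\\ q1&\text{otherwise.}\end{cases}$$

A *chain* is a maximal sequence $q,\mathrm{next}(q),\mathrm{next}(\mathrm{next}(q)),\dots$. Since $\mathrm{next}$ is injective, the chains partition the words. A chain contains exactly one word from each layer, from the layer of its first word down to the last layer.

The *bundle* $B(c)$ of a chain $c$ consists of the words of $c$ together with the anchor of its first word, if that anchor exists. A bundle has at most $k+1$ words.

**Claim 3.5.** *The bundle $B(c)$ contains the anchor of every word of $c$ that has one. If $B(c)$ has a present word, then it has a word from which all its present words can be reached along arcs inside $B(c)$.*

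*Proof.* Let $c=(q_1,\dots,q_j)$. Put $\sigma_0=\alpha(q_1)$, which may be undefined. For $i\ge1$, put $\sigma_i=q_i$ if $q_i$ is leading, and $\sigma_i=\sigma_{i-1}$ otherwise. By (1) and the definition of $\mathrm{next}$, we have $\alpha(q_i)=\sigma_{i-1}$ for every $i$. This proves the first statement.

We show by induction on $i$ that all present words among $\sigma_0,q_1,\dots,q_i$ are reachable from $\sigma_i$ inside $B(c)$. If $\sigma_i$ is absent or undefined, this means that none of these words is present. The case $i=0$ is trivial.

If $q_i$ is not leading, then it is either absent or the head of an arc from $\sigma_{i-1}=\sigma_i$, and the statement persists. Suppose that $q_i$ is leading. If $\sigma_{i-1}$ is present, then the short edge is directed from $q_i$ to $\sigma_{i-1}$, so $q_i$ reaches everything that $\sigma_{i-1}$ reaches. Otherwise no earlier word is present, and there is nothing to reach. ⌟

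A *state* of a chain $c$ is an assignment to $B(c)$ that satisfies the constraints of all short edges inside $B(c)$. By Claim 3.5, the states can be listed by choosing the image of one word and then following at most $k$ arcs. Each chain therefore has at most $nd^k$ states.

We form a new binary CSP whose variables are the chains and whose values are their states. It has two kinds of constraints.

1. If two consecutive words of a layer lie in chains $c$ and $c'$, then their values in the states of $c$ and $c'$ satisfy the thread relation.
2. Suppose that the first word $q$ of $c$ has an anchor. Let $q'$ be $q$ with its last letter removed, and let $c'$ be the chain containing $q'$. Then the states of $c$ and $c'$ agree on $\alpha(q)$.

The second condition is well defined. By (1), $\alpha(q)$ is either $q'$ or $\alpha(q')$, and both lie in $B(c')$.

**Claim 3.6.** *The new CSP is satisfiable if and only if the old one is.*

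*Proof.* A solution of the old CSP restricts to a state of each chain, and these states satisfy all the new constraints.

Conversely, take a solution of the new CSP, and give each word the value it has in the state of its own chain. We check that all states agree with this assignment. The only word of $B(c)$ outside $c$ is the anchor $\alpha(q)$ of the first word of $c$. By the second kind of constraint, it has the same value in the state of $c'$. Either $\alpha(q)$ belongs to $c'$, or it is the anchor of the first word of $c'$, which is shorter than $q$. The agreement follows by induction on the length of $q$.

Every short edge lies inside a bundle by Claim 3.5, so its constraint holds. The thread relations hold by the first kind of constraint. ⌟

**Claim 3.7.** *The primal graph of the new CSP is outerplanar.*

*Proof.* In a constraint of the second kind, $q\in c$ and $\mathrm{next}(q')\in c'$ are the two words $q'0$ and $q'1$. These are consecutive in their layer. So every edge of the primal graph arises from a constraint of the first kind.

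Order the chains lexicographically by their last words. Every word of a chain is a prefix of its last word. Hence, within any layer, the words appear in the same order as their chains.

Place the chains on a circle in this order, and suppose that two edges cross. Then there are chains $c_1<c_2<c_3<c_4$ such that $c_1,c_3$ contain consecutive words of a layer $i$, and $c_2,c_4$ contain consecutive words of a layer $j$. The chain $c_2$ misses layer $i$ but meets layer $j$, so $j>i$. The chain $c_3$ misses layer $j$ but meets layer $i$, so $i>j$. This is a contradiction. ⌟

The new CSP has fewer than $2^k$ variables and domains of size at most $nd^k$. Its relations can be written down in time $g(k)(nd^k)^2$. By Claim 3.7 and Lemma 2.2, it can be solved in time $g(k)(nd^k)^\omega$. Summing over the colorings and orientations, and enlarging $g$, gives the stated bound. ∎

### 3.4 Combining the two cases

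*Proof of Theorem 1.3.* By Lemma 3.1, only the algorithm remains. Let $H\in\mathcal W$. If $H$ is a forest, color coding finds it in time $2^{O(|V(H)|)}n^2\log n$ [1].

Otherwise, find by exhaustive search a number $k$ and a copy of $H$ as an induced subgraph of $W_k$. Both $k$ and the time spent are bounded by a computable function of $H$. Put $m=2^k$, and compute the degeneracy $d$ of $G$. If $d=0$, reject. If
$$d\ \ge\ 2\cdot4^{5m}\cdot|V(W_k)|\cdot n^{4m/r_k},$$
then $G$ contains $W_k$ by Lemma 3.3. It therefore contains $H$, and we accept.

In the remaining case we apply Lemma 3.4. Since $\omega\le3$ and $r_k\ge24km/\delta$, we have $4mk\omega/r_k\le\delta/2$. Hence $d^{k\omega}$ is at most $n^{\delta/2}$ times a computable function of $k$. The running time is $f(H)\cdot n^{\omega+\delta/2}\log n$, which is within the claimed bound. ∎

## 4 Hardness results

Throughout this section, $k\ge4$ and $s=\binom k2$. We fix a bipartite graph $H$ with $h$ vertices and $\beta(H)>320s^5$, and we write $a(x)$ for $a_H(x)$. We reduce MULTICOLORED CLIQUE with parameter $k$ to the detection of $H$.

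### 4.1 Choosing the degree threshold

In the host we construct, a vertex of one side will draw its neighbors from groups, with at most $y$ neighbors in each group. A clique makes $s$ groups available together. Without a clique, few vertices can use more than $s-1$ groups. The next lemma chooses $y$ so that this difference matters.

**Lemma 4.1.** *There are a rational $y>0$, a bipartition $(O,Z)$ of $H$, and a coloring $\chi:Z\to[s]$ with the following property. If $P$ is the set of vertices of $O$ that have more than $y$ neighbors of some one color, then*
$$|P|+\frac{64ksh}{y}\ <\ a\bigl((s-\tfrac12)y\bigr). \tag{2}$$

*Proof.* Choose $d$ with $d\cdot a(d)>320s^5h$. Put
$$\gamma=\frac{s-1/4}{s-1/2},\qquad y_i=\frac{\gamma^i d}{s-1/2}\quad(i\ge0).$$

Then $(s-\frac14)y_i=(s-\frac12)y_{i+1}$. Since $a(x)=0$ for $x\ge h$, we have
$$\sum_{i\ge0}\Bigl(a\bigl((s-\tfrac12)y_i\bigr)-a\bigl((s-\tfrac14)y_i\bigr)\Bigr)=a(d).$$

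On the other hand,
$$\sum_{i\ge0}\frac{80s^3h}{y_i}=\frac{80s^3h\,(s-\frac12)(4s-1)}{d}<\frac{320s^5h}{d}<a(d).$$

Hence some $y=y_i$ satisfies
$$a\bigl((s-\tfrac14)y\bigr)+\frac{80s^3h}{y}<a\bigl((s-\tfrac12)y\bigr).$$

Take a bipartition $(O,Z)$ that attains $a((s-\frac14)y)$, and color $Z$ uniformly and independently at random. Consider a vertex of $O$ of degree at most $(s-\frac14)y$. Its number of neighbors of a fixed color has mean at most $y-y/(4s)$ and variance at most $y$. By Chebyshev's inequality, this number exceeds $y$ with probability at most $16s^2/y$.

Summing over colors and vertices, we find a coloring with
$$|P|\le a\bigl((s-\tfrac14)y\bigr)+\frac{16s^3h}{y}.$$
As $k\le s$, we have $16s^3+64ks\le80s^3$, and (2) follows. ∎

The objects in Lemma 4.1 depend only on $H$ and $k$, and can be found by exhaustive search.

### 4.2 The reduction

Let $\Gamma$ be an instance of MULTICOLORED CLIQUE with $k$ parts. Identify the pairs of parts with $[s]$, so that each edge $e$ of $\Gamma$ has a color $\chi(e)\in[s]$.

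By adding isolated vertices, we may assume that $\Gamma$ has exactly $N^k$ vertices, where $N$ is a power of 4 that exceeds a suitable computable function of $h$ and $k$. This increases the number of vertices by at most a factor depending on $h$ and $k$.

We construct a bipartite host $G$ as follows.

- **Left vertices.** There is a vertex $(e,z)$ for every $e\in E(\Gamma)$ and $z\in Z$ with $\chi(e)=\chi(z)$. We call $e$ its *label*.
- **Ordinary right vertices.** For each $o\in O\setminus P$ there is a set $R_o$ of $N^{k+1/2}$ vertices. Each $\rho\in R_o$ receives a random set $S_\rho\subseteq V(\Gamma)$, which contains every vertex independently with probability $1/N$. The vertex $\rho$ is adjacent to $(e,z)$ if $e\subseteq S_\rho$ and $oz\in E(H)$.
- **Apices.** There are $|P|$ further right vertices, each adjacent to all left vertices.

The host has $O(h\,|V(\Gamma)|^2)$ vertices. By the definition of $P$, an ordinary right vertex has at most $y$ neighbors with any given label.

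**Lemma 4.2.** *If $\Gamma$ has a $k$-clique, then $H$ embeds into $G$ with probability at least $2/3$.*

*Proof.* Fix a $k$-clique $K$. It has exactly one edge $e_c$ of each color $c\in[s]$. For a fixed $o$, the probability that no $\rho\in R_o$ satisfies $K\subseteq S_\rho$ is
$$(1-N^{-k})^{N^{k+1/2}}\le \exp(-\sqrt N).$$

For large $N$, with probability at least $2/3$ every $R_o$ contains such a vertex $\rho_o$. In that case, map each $z\in Z$ to $(e_{\chi(z)},z)$, map each $o\in O\setminus P$ to $\rho_o$, and map $P$ bijectively to the apices. This is an embedding. ∎

For $U\subseteq E(\Gamma)$, call an ordinary right vertex $\rho$ *$U$-rich* if $S_\rho$ contains at least $s$ edges of $U$.

**Lemma 4.3.** *If $\Gamma$ has no $k$-clique, then with probability at least $2/3$ the following holds: for every $U\subseteq E(\Gamma)$ with $|U|\le h$, at most $8k|U|$ vertices are $U$-rich.*

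*Proof.* Any $s$ distinct edges of $\Gamma$ span at least $k+1$ vertices. Fix $U$ of size $u$, where $1\le u\le h$. A given vertex is $U$-rich with probability at most $h^sN^{-k-1}$, independently of the other vertices.

There are at most $hN^{k+1/2}$ ordinary right vertices. Hence the probability that at least $8ku$ of them are $U$-rich is at most $(h^{s+1}N^{-1/2})^{8ku}$. There are at most $N^{2ku}$ sets $U$ of size $u$, so the total failure probability is at most
$$\sum_{u\ge1}\bigl(h^{8k(s+1)}N^{-2k}\bigr)^u .$$
This is at most $1/3$ for large $N$. ∎

An embedding of $H$ need not use the roles we intended, and it may use many different labels. The following sampling argument handles all embeddings at once.

**Lemma 4.4.** *If the conclusion of Lemma 4.3 holds, then $H$ does not embed into $G$.*

*Proof.* Suppose that there is an embedding. The preimages of the right and left sides of $G$ form a bipartition of $H$.

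Call a vertex of $H$ *overloaded* if its degree exceeds $(s-\frac12)y$ and its image is an ordinary right vertex. At most $|P|$ vertices are mapped to apices. By the definition of $a$ and by (2), more than $64ksh/y$ vertices are overloaded.

Let $t_e$ be the number of vertices of $H$ whose images have label $e$. Form a random set $U$ by including each $e$ independently with probability
$$\pi_e=\min\{1,\ 4s\,t_e/y\}.$$
We always have $|U|\le h$, and $\mathbb E|U|\le4sh/y$.

We claim that the image $\rho$ of an overloaded vertex $v$ is $U$-rich with probability at least $1/2$. Let $E_v$ be the set of labels of the images of the neighbors of $v$. Each $e\in E_v$ is contained in $S_\rho$, and accounts for at most $\min\{y,t_e\}$ of these neighbors.

If at least $s$ labels in $E_v$ have $\pi_e=1$, the claim is immediate. Otherwise, the labels with $\pi_e=1$ account for at most $(s-1)y$ neighbors. The other labels in $E_v$ then satisfy $\sum t_e>y/2$. The number of these labels included in $U$ has mean $\mu>2s$ and variance at most $\mu$. By Chebyshev's inequality, it is smaller than $s$ with probability at most $4/\mu\le1/2$. This proves the claim.

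The expected number of $U$-rich vertices is therefore more than $32ksh/y$. By the conclusion of Lemma 4.3, it is at most $8k\cdot\mathbb E|U|\le32ksh/y$. This is a contradiction. ∎

*Proof of Theorem 1.4.* We may assume that $k\ge4$. Enumerate $\mathcal H$ until a graph $H$ with $\beta(H)>320s^5$ appears. Its size is bounded by a computable function of $k$. Construct $G$ as above. By Lemmas 4.2–4.4, with probability at least $2/3$ the graph $H$ embeds into $G$ if and only if $\Gamma$ has a $k$-clique. ∎

*Proof of Corollary 1.5.* In the first case, let $H$ have minimum degree $d+1$, and suppose that each side has at least $\eta|V(H)|$ vertices. The bipartition is unique up to order, so $a_H(d)\ge\eta|V(H)|$. Thus $\beta(H)\ge\eta d$.

In the second case, put $d=\lfloor\bar d/4\rfloor$. In any bipartition $(O,Z)$, the vertices of $O$ of degree at most $d$ are incident with at most half of the $\bar d\,|V(H)|/2$ edges. Hence $a_H(d)\ge\bar d\,|V(H)|/(4\Delta)$. When $\bar d\ge4$, we have $d\ge\bar d/8$, and so $\beta(H)\ge\bar d^{\,2}/(32\Delta)$.

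In both cases $\beta$ is unbounded, and Theorem 1.4 applies. ∎

## 5 Conclusions

Color coding is not the only source of tractable pattern classes, even among hereditary ones. The algorithm for $\mathcal W$ exploits something with no counterpart in the colored problem: a host that avoids the pattern altogether must be sparse. Indeed, the colored problem for $\mathcal W$ is W[1]-hard by [8].

The conclusion of [13] mentions girth, chromatic number, and connectivity as possible further parameters. The graphs $W_k$ are bipartite and have large girth, but excluding these two features does not restore the conjecture. For a fixed $c$, consider the hereditary class obtained by adding up to $c$ universal vertices to the members of $\mathcal W$. We can try all images of the added vertices and search in their common neighborhood, which takes time $f(H)\cdot n^{c+\omega+\delta}$. This class contains $c$-connected graphs of girth 3, chromatic number $c+2$, and arbitrarily large treewidth.

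We do not obtain a replacement for Conjecture 1.2, and two natural cases of it remain open here.

The first is bounded maximum degree. Claim 3.5 relies on every word having a neighbor in each later layer, so the degrees in $W_k$ grow with $k$. We do not know whether a class of bounded degree and unbounded treewidth can be tractable.

The second is unbounded degeneracy. Theorem 1.4 needs a bipartite pattern with many vertices of large degree on both sides, and it does not apply when the dense part is a tiny fraction of the pattern. We expect every class of unbounded degeneracy to be hard.

## References

[1] N. Alon, R. Yuster, and U. Zwick. Color-coding. *J. ACM* 42, 1995.

[2] M. Bressan. Faster algorithms for counting subgraphs in sparse graphs. *Algorithmica* 83, 2021.

[3] Y. Chen, M. Grohe, and B. Lin. The hardness of embedding grids and walls. *WG*, 2017. arXiv:1703.06423.

[4] Y. Chen, M. Thurley, and M. Weyer. Understanding the complexity of induced subgraph isomorphisms. *ICALP*, 2008.

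[5] N. Chiba and T. Nishizeki. Arboricity and subgraph listing algorithms. *SIAM J. Comput.* 14, 1985.

[6] R. Curticapean and D. Marx. Complexity of counting subgraphs: only the boundedness of the vertex-cover number counts. *FOCS*, 2014.

[7] M. R. Fellows, D. Hermelin, F. Rosamond, and S. Vialette. On the parameterized complexity of multiple-interval graph problems. *Theoret. Comput. Sci.* 410, 2009.

[8] M. Grohe. The complexity of homomorphism and constraint satisfaction problems seen from the other side. *J. ACM* 54, 2007.

[9] B. M. P. Jansen and D. Marx. Characterizing the easy-to-find subgraphs from the viewpoint of polynomial-time algorithms, kernels, and Turing kernels. *SODA*, 2015.

[10] A. Kostochka and L. Pyber. Small topological complete subgraphs of "dense" graphs. *Combinatorica* 8, 1988.

[11] B. Lin. The parameterized complexity of the $k$-biclique problem. *J. ACM* 65, 2018.

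[12] D. Marx. Can you beat treewidth? *Theory of Computing* 6, 2010.

[13] D. Marx and M. Pilipczuk. Everything you always wanted to know about the parameterized complexity of Subgraph Isomorphism (but were afraid to ask). *STACS*, 2014. arXiv:1307.2187.

[14] M. Naor, L. J. Schulman, and A. Srinivasan. Splitters and near-optimal derandomization. *FOCS*, 1995.

[15] N. L. D. Sintiari and N. Trotignon. (Theta, triangle)-free and (even hole, $K_4$)-free graphs. Part 1: Layered wheels. *J. Graph Theory* 97, 2021.

[16] J. Wang. Homomorphic-core phase transition threshold in Erdős–Rényi random graphs. arXiv:2608.24520, 2026.

[17] R. Yuster and U. Zwick. Finding even cycles even faster. *SIAM J. Discrete Math.* 10, 1997.
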